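\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Teo}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\pa}{\partial}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\fF}{\mathfrak F}
\newcommand{\sJ}{\mathsf J}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Almost global existence of typical gravity waves]{Almost Global Existence of Typical Periodic Gravity Waves on an Infinitely Deep Fluid}
\author{Claude}
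\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional, space periodic, irrotational gravity water waves in infinite depth. Solutions of size $\e$ are known to live for a time $\e^{-3}$, at which point five-wave resonances stop the Birkhoff normal form. We prove that \emph{typical} smooth solutions live for a time $\e^{-N}$, for any $N$, and stay close to a quasi-periodic traveling wave during all this time. The equation is fixed and contains \emph{no external parameter}. More generally, every small smooth datum acquires these properties, with probability close to one, after a random perturbation much smaller than the datum itself. The proof combines a rational normal form for the low modes, coupled to one fluid particle on the free surface, with an adiabatic invariant for the high modes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the long time behavior of small waves on the surface of a two dimensional perfect fluid. The flow is irrotational, the depth is infinite, gravity is the only restoring force, and the motion is periodic in the horizontal variable. Waves cannot disperse on the circle, so their fate is decided by resonances. The system has exact resonances of arbitrarily high order, and no physical parameter can move them.

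Two kinds of results describe the dynamics near rest. Berti--Feola--Pusateri \cite{BFP} proved that \emph{every} smooth datum of size $\e$ has lifespan at least $c\e^{-3}$. They expect this to be optimal, because of the five-wave resonances found in \cite{CW,DLZ}. Feola--Giuliani \cite{FG} constructed \emph{global} solutions, which are quasi-periodic traveling waves. These form finite dimensional families, so a datum chosen at random is never one of them.

It is natural to ask whether a typical small wave feels the resonances at time $\e^{-3}$, or behaves like the quasi-periodic ones. We answer this question on all polynomial time scales.

\begin{Teo}\label{thm:informal}
For every $N$, sufficiently smooth Gaussian data of size $\e$ give rise, with probability tending to one as $\e\to0$, to periodic pure gravity water waves in infinite depth which exist, and remain small, up to time $\e^{-N}$.
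\end{Teo}

We know of no earlier result which passes the time $\e^{-3}$ for typical data of this equation. The almost global existence theorems for periodic water waves \cite{BD,BMM} require surface tension, and discard a set of its values.

\subsection{Formulation of the problem}

The fluid fills the region $\{y<\eta(t,x)\}$, $x\in\T:=\R/2\pi\Z$, and $\psi$ is the trace of the velocity potential on the surface. With gravity equal to $1$, the equations are \cite{Zak,CS}
\begin{equation}\label{WW}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\frac12\psi_x^2+\frac12\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{1+\eta_x^2},
\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator. The Hamiltonian is $H=\frac12\int_\T(\psi G(\eta)\psi+\eta^2)\,dx$. The vertical and horizontal velocities at the surface are
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-\eta_xB .
\]
The particles on the surface move according to the flow $\phi$ defined by $\pa_t\phi=V(t,\phi)$, $\phi(0,x_0)=x_0$.

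We normalize $\eta$ and $\psi$ to have zero average, and set
\[
u=\frac1{\sqrt2}\big(|D|^{-\frac14}\eta+\ii|D|^{\frac14}\psi\big)=\frac1{\sqrt{2\pi}}\sum_{j\ne0}u_je^{\ii jx},\qquad I_j=|u_j|^2 .
\]
Then \eqref{WW} reads $\dot u_j=-\ii\,\pa H/\pa\bar u_j$, and the quadratic part of $H$ is $H_2=\sum\sqrt{|j|}\,I_j$. The formal Birkhoff normal form of degree four is the Zakharov--Dyachenko Hamiltonian
\begin{equation}\label{ZD}
Z(I)=\frac1{4\pi}\sum_k|k|^3\big(I_k^2-2I_kI_{-k}\big)+\frac1\pi\sum_{jk>0,\ |k|<|j|}|j|k^2\,(I_j-I_{-j})I_k .
\end{equation}

\smallskip\noindent\textbf{Random data.} Let $(g_j)_{j\neq 0}$ be independent standard complex Gaussian variables.

\begin{Def}
A \emph{profile of order $s$} is a nonincreasing sequence $(c_j)_{j\ge1}$ in $(0,1]$ such that $c_j\le Cj^{-s}$ and $c_j\le Cj^2c_{2j}$ for some constant $C$. We put $c_{-j}:=c_j$.
\end{Def}

The basic example is $c_j=j^{-s}$. The sequence $c_j=\exp(-\log^2j)$ is a profile of every order. We denote by $\|\cdot\|_m$ the norm of $H^m(\T)$.

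\begin{Teo}[Almost global existence]\label{thm:main}
Let $N\ge1$ and $r\ge10$ be integers. There are $s,\kappa>0$ such that, for every profile of order $s$, there is $\e_0>0$ with the following property. Let $0<\e<\e_0$ and consider the datum
\begin{equation}\label{data}
u_j(0)=\e\big(u_j^\star+\nu c_jg_j\big),\qquad\text{where } |u_j^\star|\le c_j,\quad \e^{1/100}\le\nu\le1,
\end{equation}
and the numbers $u^\star_j\in\C$ and $\nu$ are deterministic. With probability at least $1-\e^{1/200}$, the solution of \eqref{WW} exists for $|t|\le\e^{-N}$, and there are real numbers $\Omega_j$, independent of $t$, such that
\begin{equation}\label{mainest}
\Big\|u(t)-\frac1{\sqrt{2\pi}}\sum_{j\ne0}u_j(0)e^{\ii(jx-\Omega_jt)}\Big\|_r\le\e^{3/2},\qquad
\sup_{x_0}|\pa_{x_0}\phi(t,x_0)-1|\le\e^{1/2}
\end{equation}
for all $|t|\le\e^{-N}$. Moreover $\Omega_j=\sqrt{|j|}+\pa_{I_j}Z(I(0))+O(\e^{5/2})$ for $|j|\le\e^{-\kappa}$.
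\end{Teo}

Theorem \ref{thm:informal} is the case $u^\star=0$, $\nu=1$. Some comments are in order.

\smallskip\noindent$\bullet$ \emph{Smooth data.} For $c_j=\exp(-\log^2j)$ the datum is almost surely $C^\infty$, and the theorem applies to the same law for every $N$ and $r$.

\smallskip\noindent$\bullet$ \emph{Every small wave is close to an almost global one.} Take $c_j=j^{-s}$ and $\nu=\e^{1/100}$. For \emph{any} $u^\star$ in the unit ball of $H^s$, there are data at distance $O(\e^{1+1/100})$ from $\e u^\star$ in $H^{s-1}$ whose lifespan exceeds $\e^{-N}$. This includes the case where $u^\star$ is supported on a five-wave resonance.

\smallskip\noindent$\bullet$ \emph{Quasi-periodic behavior.} The proof shows that \eqref{mainest} still holds if the sum is restricted to $|j|\le\e^{-\kappa}$. The sum is then a quasi-periodic traveling wave. In particular no appreciable exchange of energy between the modes takes place before time $\e^{-N}$.

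\smallskip\noindent$\bullet$ \emph{What is not proved.} We do not obtain global existence, and we say nothing about the exceptional data. The index $s$ is much larger than $r$ and $N$. None of the numerical exponents is optimized.

\smallskip\noindent\textbf{Literature.}

\noindent\emph{Long time existence on the circle.} For the time $\e^{-2}$ we refer to \cite{HIT} and the references therein. The integrability of the quartic normal form was discovered in \cite{DZ,CW}. It leads to the time $\e^{-3}$ in \cite{BFP}; see also \cite{Wu,DIP}. Berti--Grande--Maspero--Staffilani \cite{BGMS} study large deviations for \eqref{WW} with Gaussian data, on time scales within the deterministic lifespan. With surface tension, the time $\e^{-N}$ was reached for almost every value of that parameter by Berti--Delort \cite{BD} and Berti--Maspero--Murgante \cite{BMM}.

\smallskip\noindent\emph{Quasi-periodic waves.} Besides \cite{FG} we mention \cite{BM,BBHM} for standing waves and \cite{FMT} for three dimensional traveling waves.

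\smallskip\noindent\emph{Growth of Sobolev norms.} Langella--Maspero--Murgante--Terracina \cite{LMMT} proved that small gravity waves with resonant constant vorticity can transfer energy to high frequencies. The cause is a resonant part of the transport term $V\pa_x$. This is one of the mechanisms we have to exclude, at every order.

\smallskip\noindent\emph{Stability without external parameters.} Amplitudes were used as parameters by Kuksin--P\"oschel \cite{KP}. Bourgain \cite{Bou} and Bernier--Faou--Gr\'ebert \cite{BFG} proved long time stability of typical small solutions of NLS, the latter by introducing rational normal forms. These were extended to generalized KdV and Benjamin--Ono equations in \cite{BG} and to the Kirchhoff equation in \cite{LX}.

\subsection{Scheme of the proof}

We do not conjugate the whole equation to a normal form. We run a bootstrap argument, with a different tool in each of three ranges of frequencies.

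\smallskip\noindent$(i)$ \emph{Low modes and a surface particle.} We truncate $H$ to the modes $|j|\le J$, where $J$ is a very small power of $1/\e$. We then add one degree of freedom $(x,p)$ with Hamiltonian $pV(x)$. The variable $x$ is the position of a particle on the surface, and $p$ is proportional to $1/\pa_{x_0}\phi$. Bounded stretching of the surface thus becomes the conservation of one more action.

The small divisors of the extended system involve the frequencies seen from the drifting particle. Their dependence on the actions is \emph{triangular} (Lemma \ref{lem:twist}): each divisor is moved by the action of the lowest mode it contains, which is also the mode with the largest variance.

\smallskip\noindent$(ii)$ \emph{Normal form by amplitude scales.} The divisors of size $\e^2c_j^2$ are far too small to be inverted at once. We remove the angles of the modes in groups, by decreasing amplitude. Every resonant term vanishes at least to order four in the modes which remain, if $p$ is counted twice. Hence the same smallness condition holds at each scale.

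\smallskip\noindent$(iii)$ \emph{Intermediate modes.} The remaining modes are so small that they obey the linearized equation. For frequencies beyond $\e^{-4}$ the group velocity can resonate with the low modes, and we do not try to control single actions. We only use that the total wave action is an adiabatic invariant to all orders (Proposition \ref{prop:adiabatic}). This needs no non-resonance condition.

\smallskip\noindent$(iv)$ \emph{Very high modes.} Above a large power of $1/\e$, energy can only move in frequency through the stretching of the surface, which $(i)$ excludes. We see this with a frequency cut-off carried by the flow $\phi$.

\subsection{Comparison with previous normal form results}

Dividing by frequencies which depend on the actions is the idea of \cite{Bou,BFG}. Treating the modes one group after another recalls P\"oschel's construction of almost periodic solutions \cite{Po}. The matrix in Lemma \ref{lem:twist}, restricted to finitely many sites, is the matrix $\mathbb A-\mathbb V$ of \cite{FG}, where it is shown to be invertible for generic sites. The good unknown \cite{Lan,AM} and the block-diagonalization in Section \ref{sec:lin} are standard, and appear in \cite{BD,BFP,FG}.

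The difference from \cite{BFG,BG,LX} is that here the dispersion law is sublinear, while the nonlinearity contains a transport term of order one. The high modes can therefore not be handled by the normal form. In \cite{BFP,FG} the transport term is straightened by a change of variables on the circle. Here the particle $(x,p)$ takes the place of that change of variables, and it is treated together with the modes, scale by scale.

\smallskip\noindent\textbf{Plan of the paper.} Section \ref{sec:fun} collects the known results we use and fixes the constants. In Section \ref{sec:four} we compute the extended normal form at order four. Section \ref{sec:rnf} contains the rational normal form and the measure estimates. Section \ref{sec:lin} deals with the linearized equation. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Functional setting}\label{sec:fun}

\subsection{The water waves vector field}

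We write \eqref{WW} as $\dot u=X(u)$, after subtracting the average in the second equation. We denote by $H_0^m$ the space of functions in $H^m$ with zero average, and by $\Pi_K$ the projector on the modes $|j|\le K$.

\begin{proposition}\label{prop:known}
Let $m\ge10$ be an integer.

$(i)$ On a ball of $H^m_0$ centered at the origin, $H$ is real analytic, and $X,V,B$ are real analytic with values in $H^{m-2}$. The function $H$ is invariant under translations, and $X,V,B$ commute with them. If $\|u\|_{10}$ is below a constant depending on $m$, then $\|X(u)\|_{m-2}\le C_m\|u\|_m$.

$(ii)$ For every $k$ there is $k'$ such that $G(\eta)-|D|$ is bounded from $H^{-k}$ to $H^k$, uniformly for $\eta$ in a small ball of $H^{k'}$.

$(iii)$ If $u(0)\in H_0^{m+2}$ is small in $H^{10}$, then \eqref{WW} has a unique local solution, continuous with values in $H^m$. It can be continued with this regularity as long as $\|u(t)\|_{10}$ stays small.
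\end{proposition}

Item $(i)$ follows from the analyticity and the tame estimates of $G(\eta)$ in \cite{BMV}. For $(ii)$ see \cite{BM} and \cite[Appendix B]{FG}. Item $(iii)$ is contained in \cite{ABZ,dP}, as stated for the circle in \cite[Theorem 1.3]{BFP}.

\begin{theorem}[\cite{DZ,CW}; see {\cite[Theorem 1.4]{BFP}}]\label{thm:ZD}
After the formal elimination of the cubic terms of $H$, the resonant part of the quartic terms is $Z(I)$ in \eqref{ZD}.
\end{theorem}

\subsection{Pseudo differential operators}

For a symbol $b(x,\xi)\in S^m$ we set $\mathrm{Op}(b)e^{\ii jx}=b(x,j)e^{\ii jx}$. We use the usual rules for boundedness, adjoints and composition. In particular, for scalar symbols of orders $m$ and $m'$, the commutator $[\mathrm{Op}(b),\mathrm{Op}(b')]$ equals $-\ii\,\mathrm{Op}(\pa_\xi b\,\pa_xb'-\pa_xb\,\pa_\xi b')$ up to order $m+m'-2$. Each such estimate involves finitely many seminorms of the symbols. Their number depends only on the orders and on the Sobolev indices.

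\subsection{Choice of the constants}\label{sec:const}

Given $N$ and $r$, we choose integers $\sigma$ and $M$, then $\kappa>0$, then an integer $s$, and finally $\e_0$. We set
\begin{equation}\label{scales}
T=\e^{-N},\qquad\tau=\e^{1/100},\qquad J_0=\e^{-M/s},\qquad J_1=\e^{-\kappa},\qquad J=J_1^2 .
\end{equation}

\noindent$\bullet$ We take $\sigma\ge100r$, and larger than an absolute constant. Then $M$ is large in terms of $N$ and $\sigma$.

\noindent$\bullet$ We write $A\lesssim A'$ if $A\le CA'$, where $C$ may depend on all the constants and on the profile, but not on $\e,\nu,u^\star,t$. We write
\[
A\prec A'\qquad\text{if }A\lesssim J^{C_*}A'\text{ with $C_*$ depending only on $N$ and $M$.}
\]
Only finitely many exponents $C_*$ occur. We take $\kappa$ so small that $J^{C_*}\le\e^{-1/1000}$ for all of them, and $J^{r+1}\le\e^{-1}$.

\noindent$\bullet$ We take $s\ge\sigma+10$ so large that $J_0\le J_1^{1/2}$ and $J_0^{C'}\le\e^{-1/10}$. Here $C'$ ranges over finitely many exponents which occur in Section \ref{sec:proof} and do not depend on $s$.

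\section{The normal form at order four with a surface particle}\label{sec:four}

\subsection{The extended Hamiltonian}

Let $\cJ=\{j\in\Z:0<|j|\le J\}$. In this section and the next, $u\in\C^\cJ$ is identified with a trigonometric polynomial. The phase space consists of the points $z=(u,x,p)$ with $x,p\in\R$. The vector field $X_F$ of a Hamiltonian $F$ is
\[
\dot u_j=-\ii\,\pa_{\bar u_j}F,\qquad\dot x=\pa_pF,\qquad\dot p=-\pa_xF,
\]
and $\{F,G\}:=dF(X_G)$. To complexify, we treat $u_j^+=u_j$ and $u_j^-=\bar u_j$ as independent variables, with $I_j=u_j^+u_j^-$. We consider
\[
K^0(u,x,p)=H(u)+p\,V(u)(x).
\]
Translation by $x$ multiplies $u_j^\pm$ by $e^{\pm\ii jx}$. So, by Proposition \ref{prop:known}$(i)$, $K^0$ is holomorphic and bounded for $|u_j^\pm|\le cJ^{-11}$, $|\mathrm{Im}\,x|\le4/J$, $|p|\le1$. We give \emph{weight} $1$ to $u_j^\pm$ and weight $2$ to $p$, and we write $K^0_m$ for the Taylor terms of weight $m$. For $m\le 6M$ their coefficients are $\prec1$.

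For $\ell\in\Z^\cJ$ put $|\ell|=\sum|\ell_j|$ and
\[
\mu(\ell)=\sum_jj\ell_j,\qquad\omega\cdot\ell=\sum_j\sqrt{|j|}\,\ell_j,\qquad
e_\ell=e^{\ii\mu(\ell)x}\prod_{\ell_j>0}(u_j^+)^{\ell_j}\prod_{\ell_j<0}(u_j^-)^{-\ell_j}.
\]
By translation invariance, each $K^0_m$ has the form
\begin{equation}\label{form}
F=\sum_\ell F_\ell(I,p)\,e_\ell,\qquad F_\ell(I,0)=0\ \text{ whenever }\mu(\ell)\ne0 .
\end{equation}
The last condition says that $F$ does not depend on $x$ when $p=0$. It is preserved by Poisson brackets. For $h=h(I,p)$ we have
\begin{equation}\label{Dl}
\{e_\ell,h\}=-\ii(D_\ell h)\,e_\ell,\qquad D_\ell h:=\ell\cdot\pa_Ih-\mu(\ell)\,\pa_ph .
\end{equation}
We call $\ell$ \emph{resonant} if $\omega\cdot\ell=0$. The part of $F$ carried by resonant $\ell$ is denoted by $\av F$. It is the time average of $F$ along the flow of $H_2$, so $\av{\{F,H_2\}}=0$. We call $F$ resonant if $F=\av F$. Throughout, $L$ is a bound for $|\ell|$ which depends only on $N$ and $M$.

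\begin{lemma}\label{lem:res}
$(i)$ If $|\ell|\le L$ and $\omega\cdot\ell\ne0$, then $|\omega\cdot\ell|^{-1}\prec1$.

$(ii)$ If $\ell\ne0$ is resonant, then $|\ell|\ge2$. If in addition $|\ell|\le3$, then $\mu(\ell)\ne0$.
\end{lemma}

\begin{proof}
$(i)$ The number $\omega\cdot\ell$ is an algebraic integer of degree at most $2^L$. Its conjugates are bounded by $L\sqrt J$, and their product is a nonzero integer.

$(ii)$ No $\ell$ with $|\ell|=1$ is resonant. If $|\ell|=2$, then $\ell_j=-\ell_{-j}=1$ for some $j$, and $\mu(\ell)=2j$. If $|\ell|=3$, the three indices satisfy $\sqrt{|j_1|}=\sqrt{|j_2|}+\sqrt{|j_3|}$. Hence $|j_1|>|j_2|+|j_3|$ and $\mu(\ell)\neq0$.
\end{proof}

\subsection{The terms of weight four}

By Lemma \ref{lem:res}, $\av{K_3^0}=0$. Hence there is a unique $\chi_3$ with $\av{\chi_3}=0$ and $\{\chi_3,H_2\}=K_3^0$. After composition with the time one flow of $\chi_3$, the terms of weight four are $K_4^0+\frac12\{K_3^0,\chi_3\}$.

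\begin{proposition}\label{prop:four}
We have $\av{K_4^0+\frac12\{K_3^0,\chi_3\}}=\mathcal Z-Q$, where
\[
\mathcal Z(I,p)=Z(I)+p\,\mathtt m(I)+\mathsf c\,p^2,\qquad\mathtt m(I)=\frac1\pi\sum_{j\in\cJ}j|j|I_j,\qquad|\mathsf c|\prec1 .
\]
Here $Q(u)$ is a real, resonant, translation invariant quartic polynomial with coefficients $\prec1$. Each of its monomials contains an index of modulus larger than $J/2$.
\end{proposition}

\begin{proof}
We have $K_3^0=H_3+pV_1$ and $K_4^0=H_4+pV_2$, where $V_1=\psi_x$ and $V_2=-\eta_x|D|\psi$. Write $\chi_3=\chi+p\,\Xi$. Then $\{\chi,H_2\}=H_3$ and $\{\Xi,H_2\}=V_1$, so that $\Xi=|D|^{-1}\eta_x$. Moreover
\[
\{K_3^0,\chi_3\}=\{H_3,\chi\}+p\big(\{H_3,\Xi\}+\{V_1,\chi\}+\Xi\,\pa_xV_1-V_1\pa_x\Xi\big)+p^2\{V_1,\Xi\}.
\]
The bracket $\{V_1,\Xi\}$ is a constant.

Consider a monomial of $\{H_3,\chi\}$ whose indices all have modulus at most $J/2$. The index contracted in the bracket has modulus at most $J$, so the truncation does not affect the coefficient. Theorem \ref{thm:ZD} now gives the terms independent of $p$.

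It remains to compute the coefficient of $p$. Since $\{\cdot,H_2\}$ is a derivation for products and for brackets, averaging gives $\av{\{H_3,\Xi\}}=\av{\{V_1,\chi\}}$ and $\av{V_1\pa_x\Xi}=-\av{\Xi\,\pa_xV_1}$. The coefficient is therefore
\begin{equation}\label{coefp}
\av{V_2}+\av{\Xi\,\pa_xV_1}+\pa_x\av{\{\psi,\chi\}} .
\end{equation}
The average of a quadratic expression only pairs modes with the same $|j|$. Fix $k>0$ and keep the modes $\pm k$. Then $\eta=\mathrm{Re}\,A$ and $\psi=k^{-1/2}\,\mathrm{Im}\,A$, where $A=\pi^{-1/2}k^{1/4}(u_ke^{\ii kx}+u_{-k}e^{-\ii kx})$. The flow of $H_2$ multiplies $A$ by $e^{-\ii\sqrt kt}$. Thus
\begin{equation}\label{avs}
\av{\eta\psi}=0,\qquad\av{\eta\psi_x}=-\av{\eta_x\psi}=\frac{\mathrm{Im}(\bar AA_x)}{2\sqrt k}=\frac k{2\pi}(I_k-I_{-k}).
\end{equation}
The last expression does not depend on $x$. The contribution of the modes $\pm k$ to each of the first two terms of \eqref{coefp} is $k\av{\eta\psi_x}$. Summing over $k$ gives $\mathtt m(I)$.

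For the third term, we average the identity $\{\{\eta,\chi\},H_2\}=|D|\{\psi,\chi\}+\{\eta,H_3\}$. The quadratic part of $G(\eta)\psi$ gives
\[
\{\eta,H_3\}=-\Pi_J\big(\pa_x(\eta\psi_x)+|D|(\eta|D|\psi)\big),
\]
which has zero time average by \eqref{avs}. Hence $|D|\av{\{\psi,\chi\}}=0$, and the third term of \eqref{coefp} vanishes.
\end{proof}

From now on we work with
\begin{equation}\label{K}
K:=K^0+Q .
\end{equation}
Its normal form of weight four is exactly $\mathcal Z$.

\begin{lemma}[Twist condition]\label{lem:twist}
Let $\ell\ne0$, and let $k$ be an index of smallest modulus in $\supp\ell$. Then
\[
\pa_{I_k}D_\ell\mathcal Z=-\frac{|k|^3}{2\pi}\,\ell_k .
\]
\end{lemma}

\begin{proof}
The left side is $\sum_j\ell_j\big(\pa_{I_j}\pa_{I_k}Z-jk|k|/\pi\big)$. By \eqref{ZD}, $\pa_{I_j}\pa_{I_k}Z=jk|k|/\pi$ if $|j|>|k|$ or $j=-k$, while $\pa_{I_k}^2Z=|k|^3/2\pi$.
\end{proof}

\section{Rational normal form and dynamics of the low modes}\label{sec:rnf}

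For $j\in\cJ$ we introduce the weights
\begin{equation}\label{weights}
\alpha_j=\tau^{-1}\e c_j,\qquad\beta_j=\alpha_j+\check\beta_j,\qquad\check\beta_j=\e^M\big(1+|j|/J_1\big)^{M/(5\kappa)} .
\end{equation}
We have $\e^M\le\check\beta_j\lesssim\e^{4M/5}$ for all $j\in\cJ$. Moreover $\check\beta_j\lesssim\e^M$ for $|j|\le J_1$, and $\check\beta_j\gtrsim\e^{4M/5}$ for $|j|\ge J/10$. The growth of $\check\beta_j$ leaves room for the error made by truncating at $J$. We measure vectors in the norm
\[
|(u,x,p)|_\beta=\max\big\{\max_j|u_j^\pm|/\beta_j,\ J|x|,\ \e^{-3M}|p|\big\}.
\]
Let $\PP$ be the law of $(u_j(0))_{j\in\cJ}$ in \eqref{data}. The main result of this section is the following.

\begin{proposition}\label{prop:low}
There is an open set $\cG\subset\cG_0:=\{u\in\C^\cJ:|u_j|<\alpha_j\ \forall j\}$ with $\PP(\cG)\ge1-\e^{1/150}$ such that the following holds. To each $u\in\cG$ correspond real numbers
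\[
\Omega_j=\sqrt{|j|}+\pa_{I_j}Z(I(u))+O(\e^{5/2}),\qquad j\in\cJ .
\]
Let $z(t)=(u(t),x(t),p(t))$ be a real $C^1$ curve on $[0,T_*]$, $T_*\le T$, with $u(0)=u$, $p(0)=\e^{3M}$ and
\begin{equation}\label{forced}
|\dot z-X_K(z)|_\beta\le\e^{M/12}.
\end{equation}
Then, on $[0,T_*]$,
\begin{equation}\label{lowconcl}
|u_j(t)-e^{-\ii\Omega_jt}u_j(0)|\le\e^{4/5}\beta_j,\qquad|p(t)/p(0)-1|\le\e^{4/5}.
\end{equation}
\end{proposition}

\subsection{A scale of Hamiltonians}

Let $n_*=50N+2$. For $1\le n\le n_*$ we set
\begin{equation}\label{rhon}
\rho_n=\tau^{n-2}\e,\qquad d_n=\tau^7\rho_n^2,\qquad\delta_n=\tau^8\rho_n^2,\qquad\cJ_n=\{j\in\cJ:\alpha_j\le\rho_n\}.
\end{equation}
Then $\cJ_1=\cJ$ and $\rho_{n_*}^2=\e^{N+2}$. For $j\in\cJ_n$ we have $\beta_j\le2\rho_n$. The small parameter of the scheme is
\[
\theta:=\frac{\rho_1\rho_n^4}{d_n\delta_n}=\tau^{-15}\rho_1=\e^{0.84},
\]
which does not depend on $n$.

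At stage $n$ we are given a center $\zeta^{(n)}\in\R^\cJ$ with $0\le\zeta^{(n)}_j\le4\alpha_j^2$. For the preliminary stage $n=0$ we put $\rho_0=\rho_1$, $\delta_0=100\rho_1^2$, $\cJ_0=\cJ$ and $\zeta^{(0)}=0$. We use the complex domains
\begin{align*}
P_n(A)&=\{(I,p):\ |I_j-\zeta_j^{(n)}|<A\delta_n,\ |p|<A\delta_n\},\\
\cU_n(A)&=\{z:\ |u_j^\pm|<A\beta_j,\ |I_j-\zeta_j^{(n)}|<A\delta_n,\ |p|<A\e^{2M},\ |\mathrm{Im}\,x|<A/J\}.
\end{align*}
The number $A$ starts from $4$. Each of the finitely many operations below lowers it by a fixed amount, so small that $A\ge3$ at the end. We usually omit it.

Let $\fF_n$ be the class of real Hamiltonians of the form \eqref{form} with $|\ell|\le L$ and $\supp\ell\subset\cJ_n$, whose coefficients are rational functions, bounded and holomorphic on $P_n$. We set
\[
\|F\|_{(n)}=\sum_\ell\rho_n^{|\ell|}\sup_{P_n}|F_\ell| .
\]
Note that $|F|\lesssim\|F\|_{(n)}$ on $\cU_n$. The coefficients may depend on \emph{all} the actions. Brackets increase $|\ell|$, but their total number is fixed in terms of $N$ and $M$, and this determines $L$.

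\begin{lemma}\label{lem:est}
Let $F,G\in\fF_n$. After lowering $A$, the following holds.

$(i)$ $\|\{F,G\}\|_{(n)}\prec\delta_n^{-1}\|F\|_{(n)}\|G\|_{(n)}$.

$(ii)$ Put $\varrho=\delta_n^{-1}\|F\|_{(n)}$. On $\cU_n$ the vector field $X_F$ satisfies
\[
|\dot u_j^\pm|\prec\varrho\beta_j,\qquad|\dot x|\prec\varrho,\qquad|\dot p|\prec\varrho|p|,\qquad|\dot I_j|\prec\varrho\,\delta_n .
\]
At the points where $p=0$ and $|u_k^\pm|\le2\alpha_k$ for all $k$, we also have $|\dot u_j^\pm|\prec\varrho\alpha_j$.
\end{lemma}

\begin{proof}
$(i)$ By \eqref{Dl},
\[
\{F_\ell e_\ell,G_{\ell'}e_{\ell'}\}=\ii\big(G_{\ell'}D_{\ell'}F_\ell-F_\ell D_\ell G_{\ell'}\big)e_\ell e_{\ell'}+F_\ell G_{\ell'}\{e_\ell,e_{\ell'}\}.
\]
Both $e_\ell e_{\ell'}$ and the boundedly many terms of $\{e_\ell,e_{\ell'}\}$ are of the form $e_{\ell+\ell'}$ times a monomial in the actions $I_k$, $k\in\cJ_n$. These actions are $\lesssim\rho_n^2$ on $P_n$. By Cauchy's estimate, $D_\ell$ costs a factor $\prec\delta_n^{-1}$. The bracket $\{e_\ell,e_{\ell'}\}$ costs $\rho_n^{-2}\lesssim\delta_n^{-1}$.

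$(ii)$ If $\mu(\ell)\ne0$, Schwarz's lemma gives $|F_\ell|\lesssim\delta_n^{-1}|p|\sup|F_\ell|$. This yields the bound on $\dot p$. The bounds on $\dot x$ and $\dot I_j$ are immediate.

Consider $\pa_{u_j^\mp}(F_\ell e_\ell)$. If the derivative falls on $F_\ell$, it produces $u_j^\pm\pa_{I_j}F_\ell$, and these terms add up to $O(\varrho\beta_j)$. The terms in which it falls on $e_\ell$ with $\mu(\ell)\ne0$ add up to $O(\varrho\e^{2M}/\rho_n)$, which is $O(\varrho\beta_j)$.

In the remaining case $\mu(\ell)=0$ and $j\in\supp\ell$. It suffices to show that the product of the weights $\beta_k$ of the other $|\ell|-1$ factors of $e_\ell$ is $\prec\beta_j\rho_n^{|\ell|-2}$. By the definition of a profile,
\begin{equation}\label{doubling}
\alpha_k\prec\alpha_j\qquad\text{for }|k|\ge|j|/L .
\end{equation}
Let $k_1$ be an index of largest modulus among the other factors. Since $\mu(\ell)=0$, we have $|k_1|\ge|j|/L$. If $|k_1|\le2|j|$, then $\beta_{k_1}\prec\beta_j$ and we are done. Otherwise a further factor has an index with $|k_2|\ge(|k_1|-|j|)/L\ge|j|/L$. Then
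\[
\beta_{k_1}\beta_{k_2}\prec\alpha_j\rho_n+\e^{8M/5}\lesssim\beta_j\rho_n,
\]
and we are done again. When $p=0$ only the terms with $\mu(\ell)=0$ contribute, and \eqref{doubling} with $k=k_1$ gives the last assertion.
\end{proof}

Suppose that $\chi\in\fF_n$ and $\|\chi\|_{(n)}\prec\theta\delta_n$. By Lemma \ref{lem:est}, the flow of $\chi$ for times in $[-1,1]$ is holomorphic on $\cU_n$, after lowering $A$. Its displacements satisfy
\begin{equation}\label{disp}
|\Delta u_j^\pm|\prec\theta\beta_j,\qquad|\Delta x|\prec\theta,\qquad|\Delta p|\prec\theta|p|,\qquad|\Delta I_j|\prec\theta\delta_n .
\end{equation}
On $\{p=0\}$ it induces a Hamiltonian flow in $u$ alone. For this flow $|\Delta u_j|\prec\theta\alpha_j$, if the initial point satisfies $|u_k|\le\frac32\alpha_k$ for all $k$. We call \emph{admissible at stage $n$} a composition of a bounded number of such time one flows.

\subsection{The iterative scheme}

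Let $u\in\cG_0$. We construct maps $\Phi_n$, admissible at stage $n$, and functions $h_n(I,p)$. We set $u^{(0)}=u$, we let $u^{(n+1)}$ be the image of $u^{(n)}$ under $\Phi_n^{-1}$ at $p=0$, and we take $\zeta^{(n)}=I(u^{(n)})$ for $n\ge1$. Then
\begin{equation}\label{close}
|u_j^{(n)}-u_j|\prec\theta\alpha_j .
\end{equation}
By \eqref{disp}, $P_{n+1}\subset P_n(1)$, $\cU_{n+1}(A)\subset\cU_n(A)$, and $\Phi_n$ is defined on $\cU_{n+1}$.

For $1\le n<n_*$, let $\mathcal L_n$ be the set of resonant $\ell$ with $|\ell|\le L$, $\supp\ell\subset\cJ_n$ and $\supp\ell\not\subset\cJ_{n+1}$. The non-resonance sets are defined inductively by
\begin{equation}\label{NR}
\cG_n=\big\{u\in\cG_{n-1}:\ |D_\ell h_n(\zeta^{(n)},0)|>d_n\ \ \forall\,\ell\in\mathcal L_n\big\},\qquad\cG:=\cG_{n_*-1}.
\end{equation}

\begin{lemma}[Normal form]\label{lem:nf}
Let $1\le n\le n_*$ and $u\in\cG_{n-1}$. There are admissible maps $\Phi_0,\dots,\Phi_{n-1}$ such that, on $\cU_n$,
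\begin{equation}\label{nf}
K\circ\Phi_0\circ\dots\circ\Phi_{n-1}=h_n+F_n+R_n,\qquad h_n=H_2+\mathcal Z+\sum_{m=1}^{n-1}\gamma_m(I,p).
\end{equation}
Here $F_n\in\fF_n$ is resonant, and
\begin{equation}\label{nfest}
\|F_n\|_{(n)}\prec\rho_1\rho_n^4,\qquad\sup_{P_m}|\gamma_m|\prec\rho_1\rho_m^4,\qquad\sup_{\cU_n}|R_n|\prec\e^{5M}.
\end{equation}
The rational expressions of $\gamma_m$, $F_n$ and of the generators of the maps $\Phi_m$ do not depend on $u$.
\end{lemma}

\begin{proof}
\emph{The case $n=1$.} We perform the polynomial Birkhoff normal form with respect to $H_2$ for the weights $m=3,\dots,6M$. By Lemma \ref{lem:res}$(i)$, the generator $\chi_m$ of weight $m$ has coefficients $\prec1$. Thus $\|\chi_m\|_{(0)}\prec\rho_1^3\lesssim\theta\delta_0$, and the composition $\Phi_0$ of the flows is admissible.

We stop the Taylor series of $K$, and all the Lie series, at weight $6M$. The remainders are $\prec\rho_1^{6M}\le\e^{5M}$ on $\cU_0$. By Proposition \ref{prop:four} and \eqref{K}, the terms of weight at most four are $H_2+\mathcal Z$. The others form a resonant polynomial $F_1$ with weights at least five, so $\|F_1\|_{(1)}\prec\rho_1^5$.

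\smallskip\noindent\emph{From $n$ to $n+1$.} Let $u\in\cG_n$. Cauchy's estimate gives, on $P_m$,
\begin{equation}\label{gam}
|\pa\gamma_m|\prec\tau^{-8}\rho_1\rho_m^2,\qquad|\pa^2\gamma_m|\prec\tau^{-16}\rho_1=\e^{0.83}.
\end{equation}
Hence $|\pa^2h_n|\prec1$ on $P_n$. Since $\delta_n=\tau d_n$, condition \eqref{NR} implies $|D_\ell h_n|\ge d_n/2$ on $P_n$ for all $\ell\in\mathcal L_n$.

Let $F\in\fF_n$ be resonant, with $\|F\|_{(n)}\prec\rho_1\rho_n^4$. Write $F=F^\sharp+F^\flat$, where $F^\sharp$ collects the terms with $\ell\in\mathcal L_n$. Set
\[
\chi=\sum_{\ell\in\mathcal L_n}\frac{\ii F_\ell}{D_\ell h_n}\,e_\ell\in\fF_n,\qquad\text{so that}\qquad\{h_n,\chi\}=-F^\sharp .
\]
We have $\|\chi\|_{(n)}\lesssim d_n^{-1}\|F^\sharp\|_{(n)}\prec\theta\delta_n$. With $\mathrm{ad}=\{\cdot,\chi\}$, the time one flow of $\chi$ transforms $h_n+F$ into $h_n+F'$, where
\[
F'=F^\flat+\sum_{i=1}^{10M}\Big(\frac{\mathrm{ad}^iF}{i!}-\frac{\mathrm{ad}^iF^\sharp}{(i+1)!}\Big),
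\]
plus an integral Taylor remainder. By Lemma \ref{lem:est}$(i)$ this remainder is $\prec\theta^{10M}\le\e^{5M}$, and
\[
\|F'-F^\flat\|_{(n)}\prec\frac{\|F\|_{(n)}\|F^\sharp\|_{(n)}}{\delta_nd_n}\prec\theta\|F^\sharp\|_{(n)} .
\]
So $F'$ satisfies the same assumptions as $F$, and $\|(F')^\sharp\|_{(n)}\prec\theta\|F^\sharp\|_{(n)}$.

We start from $F=F_n$ and repeat this step $10M$ times, always with the same $h_n$. This defines $\Phi_n$. The last $F^\sharp$ is $\prec\e^{5M}$ and goes into $R_{n+1}$, together with the earlier remainders composed with the flows. We let $\gamma_n$ be the term $\ell=0$ of the last $F^\flat$, and $F_{n+1}=F^\flat-\gamma_n\in\fF_{n+1}$.

It remains to pass to the norm of stage $n+1$. The terms with $|\ell|\ge4$ gain a factor $\tau^{|\ell|}\le\tau^4$. By Lemma \ref{lem:res}$(ii)$, the other terms have $|\ell|\ge2$ and $\mu(\ell)\ne0$. Their coefficients vanish at $p=0$, so they gain a further factor $\delta_{n+1}/\delta_n=\tau^2$ by Schwarz's lemma. Therefore
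\[
\|F_{n+1}\|_{(n+1)}\lesssim\tau^4\|F^\flat\|_{(n)}\prec\rho_1\rho_{n+1}^4 .
\]
All the operations are algebraic. The centers only determine the domains on which the estimates hold.
\end{proof}

In particular the sets $\cG_n$ are open.

\subsection{Measure estimates}

\begin{lemma}\label{lem:meas}
We have $\PP(\cG)\ge1-\e^{1/150}$.
\end{lemma}

\begin{proof}
Under $\PP$ the $u_j$ are independent Gaussian variables, with mean $\e u_j^\star$ and standard deviation $\e\nu c_j\ge\tau^2\alpha_j$. The complement of $\cG_0$ has probability less than $\e$.

Fix $1\le n<n_*$ and $\ell\in\mathcal L_n$. Let $\mathcal B$ be the set of $u\in\cG_{n-1}$ with $|D_\ell h_n(\zeta^{(n)},0)|\le d_n$, and let $\mathcal B'$ be its image under $u\mapsto u^{(n)}$. This map is a composition of Hamiltonian flows whose generators do not depend on $u$. It is therefore injective and preserves volume. By \eqref{close} it changes the exponent of the Gaussian density by $\prec\theta\tau^{-4}$. Hence $\PP(\mathcal B)\le2\PP(\mathcal B')$.

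Let $k$ be an index of smallest modulus in $\supp\ell$. The profile is nonincreasing, so $\rho_{n+1}<\alpha_k\le\rho_n$. Take two points of $\mathcal B'$ which differ only in the $k$-th coordinate. Their actions $\zeta,\zeta'$ satisfy $|\zeta_k-\zeta_k'|\lesssim\rho_n^2$. We claim that
\begin{equation}\label{gamdiff}
|D_\ell\gamma_m(\zeta,0)-D_\ell\gamma_m(\zeta',0)|\prec\e^{0.83}\rho_n^2,\qquad1\le m<n .
\end{equation}
If $m\le n-5$, then $\delta_m\ge\tau^{-2}\rho_n^2$. The segment $[\zeta,\zeta']\times\{0\}$ then lies in the polydisc $P_m$ of the first point, and we use the second bound in \eqref{gam}. If $m\ge n-4$, then $\rho_m^2\le\tau^{-8}\rho_n^2$, and we apply the first bound in \eqref{gam} to each point separately. This proves the claim.

The right side of \eqref{gamdiff} is much smaller than $d_n$, and $D_\ell H_2=0$. So Lemma \ref{lem:twist} gives $|\zeta_k-\zeta'_k|\lesssim d_n$. Thus each section of $\mathcal B'$ in the variable $u_k$ lies in an annulus or disc of area $\lesssim d_n$. By Fubini's theorem,
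\[
\PP(\mathcal B')\lesssim\frac{d_n}{\tau^4\alpha_k^2}\le\frac{\tau^7\rho_n^2}{\tau^6\rho_n^2}=\tau .
\]
The number of pairs $(n,\ell)$ is $\prec1$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:low}}

Let $u\in\cG$. Put $\Phi=\Phi_0\circ\dots\circ\Phi_{n_*-1}$ and $N_1=n_*(N+3)$. Let $h,F,R$ be the terms of \eqref{nf} for $n=n_*$, and write $\zeta=\zeta^{(n_*)}$ and $\delta=\delta_{n_*}=\tau^8\e^{N+2}$. Define
\[
\Omega_j=\pa_{I_j}h(\zeta,0).
\]
The expansion of $\Omega_j$ follows from \eqref{close} and \eqref{gam}. We shall use repeatedly that a displacement of size $O(\e^{N+3}\beta_j)$ in the variables $u_j^\pm$ changes the actions by much less than $\delta$.

\smallskip\noindent\emph{The initial point.} We claim that the map $p\mapsto\Phi_n^{-1}\circ\dots\circ\Phi_0^{-1}(u,x(0),p)$ is holomorphic on the disc $|p|<\e^{2M+n(N+3)}$. This is clear for $n=0$. If it holds for $n$, we apply Schwarz's lemma on the disc which is smaller by the factor $\e^{N+3}$. There the $u$-components are within $O(\e^{N+3}\beta_j)$ of $u^{(n+1)}$. So the values lie in $\cU_{n+1}(2)$, and the claim holds for $n+1$.

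Since $M$ is large, $\Phi^{-1}(z(0))$ is well defined. Its $u$-components are within $O(\e^{M-N_1}\beta_j)$ of $u^{(n_*)}$, and its $p$-component is $(1+o(1))\e^{3M}$.

\smallskip\noindent\emph{The transformed equation.} Let $f=\dot z-X_K(z)$. Let $\tilde z=(\tilde u,\tilde x,\tilde p)$ solve
\[
\dot{\tilde z}=X_h(\tilde z)+X_F(\tilde z)+\mathcal E,\qquad\mathcal E:=X_R(\tilde z)+d\Phi(\tilde z)^{-1}f(t),\qquad\tilde z(0)=\Phi^{-1}(z(0)).
\]
We follow it as long as it stays in $\cU_{n_*}(2)$ with $|\tilde p|\le2\e^{3M}$. The map $\Phi$ is symplectic, so $\Phi(\tilde z)=z$ by uniqueness for ordinary differential equations.

We apply Cauchy's estimate on balls of radius $\e^{N+3}$ for the norm $|\cdot|_\beta$. By \eqref{disp}, the differential of each $\Phi_n^{-1}$ has norm $\lesssim\e^{-N-3}$ at the relevant point. In the same way $|X_R|_\beta\le\e^M$, by \eqref{nfest}. Hence, $M$ being large,
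\[
|\mathcal E|_\beta\lesssim\e^M+\e^{M/12-N_1}\le\e^{3N+10}.
\]
The flow of $h$ preserves the actions and $\tilde p$, and $|\pa_{I_j}h-\Omega_j|\prec\delta$ on $P_{n_*}$. We apply Lemma \ref{lem:est}$(ii)$ to $F$, for which $\|F\|_{(n_*)}\prec\rho_1\e^{2N+4}$ and $\varrho\prec\e^{N+2}$. We obtain
\[
\Big|\frac d{dt}|\tilde u_j|^2\Big|\prec\e^{2N+4},\qquad|\dot{\tilde u}_j+\ii\Omega_j\tilde u_j|\prec\e^{N+2}\beta_j,\qquad|\dot{\tilde p}|\prec\e^{N+2}\e^{3M}.
\]
Over a time $T=\e^{-N}$ the actions move by $\prec\e^{N+4}$, which is much less than $\delta$. The quantities $e^{\ii\Omega_jt}\tilde u_j/\beta_j$ and $\e^{-3M}\tilde p$ move by $\prec\e^2$. So $\tilde z$ does not leave the domain before time $T_*$. Returning to $z=\Phi(\tilde z)$ by means of \eqref{disp}, we get \eqref{lowconcl}. \qed

\section{The linearized operator}\label{sec:lin}

\subsection{The good unknown}

Let $v(t)$ be a small smooth curve in the phase space of \eqref{WW}. It need not be a solution. Let $\eta,V,B$ be the functions associated with $v$, and put $a=1+\pa_tB+VB_x$. For a vector $w$ with real components $(\hat\eta,\hat\psi)$ we set
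\[
\Gamma_vw=(\hat\eta,\ \hat\psi-B\hat\eta),\qquad E^m=H^{m-\frac14}\times H^{m+\frac14},\qquad E=E^0 .
\]
If $B$ is bounded in $C^{k+2}$, then
\begin{equation}\label{Gam}
\|w\|_{-1/2}\lesssim\|\Gamma_vw\|_E\lesssim\|w\|_{1/2},\qquad\|\Gamma_vw\|_{E^{-k-1}}\lesssim\|w\|_{-k}.
\end{equation}

Suppose that $\dot w=dX(v)w+f$, and let $W=\Gamma_vw=(W_1,W_2)$. By the shape derivative formula \cite{Lan} (see \cite[Sections 7--8]{FG}), the components of $dX(v)w$ are
\[
G(\eta)W_2-\pa_x(V\hat\eta),\qquad-(1+BV_x)\hat\eta-V\hat\psi_x+BG(\eta)W_2,
\]
up to the average of the second one. A direct computation then gives
\begin{equation}\label{lin}
\dot W=(\mathcal A+\mathcal R)W+\Gamma_vf,\qquad
\mathcal A=\begin{pmatrix}-\pa_x\circ V&\Lambda\\-a&-V\pa_x\end{pmatrix},\qquad\Lambda=\max(1,|D|).
\end{equation}
The operator $\mathcal R$ contains $G(\eta)-\Lambda$ and the average just mentioned. By Proposition \ref{prop:known}$(ii)$, it maps $E^{-k}$ to $E^k$ boundedly if $v$ is small in $H^{k'}$, for a suitable $k'$.

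\subsection{Block-diagonalization and the wave action}

\begin{proposition}[Adiabatic invariance]\label{prop:adiabatic}
For every integer $k\ge1$ there are $k'$ and $c,C>0$ with the following property. Assume that $\|\pa_t^mv\|_{k'}\le c$ on $[0,T_*]$ for all $m\le k'$. Then every solution of $\dot W=(\mathcal A+\mathcal R)W+\mathcal F$ satisfies
\[
\|W(t)\|_E\le C\|W(0)\|_E+C\int_0^t\big(\|W\|_{E^{-k}}+\|\mathcal F\|_E\big)\,dt' .
\]
The constants do not depend on $T_*$.
\end{proposition}

\begin{proof}
The term $\mathcal RW$ can be included in $\mathcal F$. Let $\sJ=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Call a real $2\times2$ matrix of operators $\mathcal B$ \emph{Hamiltonian} if $\sJ\mathcal B$ is symmetric. The operator $\mathcal A$ is Hamiltonian. The class is closed under commutators, and it is preserved by time dependent symplectic changes of variables. The skew-symmetric and the symmetric part of a Hamiltonian operator are both Hamiltonian. The first commutes with $\sJ$ and the second anticommutes with $\sJ$.

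Set $\mathcal M=\Lambda^{-1/4}a^{1/4}$ and $U=(\mathcal MW_1,(\mathcal M^*)^{-1}W_2)$. This change is symplectic, and $\|U\|_m\simeq\|W\|_{E^m}$ for $|m|\le k$. By symbolic calculus the new generator is
\begin{equation}\label{gen}
\mathcal B=-\mathcal T+\sJ\mathcal O+\mathcal S+\mathcal C,\qquad\mathcal T=V\pa_x+\tfrac12V_x,\qquad\mathcal O=a^{1/4}\Lambda^{1/2}a^{1/4}.
\end{equation}
Here $\mathcal S$ and $\mathcal C$ are Hamiltonian pseudo differential operators of order $0$, with $\mathcal S$ skew-symmetric and $\mathcal C$ symmetric.

Suppose that $\mathcal C$ has order $-n/2$ for some $n\ge0$. The operator
\[
\Theta=-\tfrac14\sJ(\mathcal O^{-1}\mathcal C+\mathcal C\mathcal O^{-1})
\]
is symmetric and anticommutes with $\sJ$. It is thus Hamiltonian, and its order is $-(n+1)/2$. Since $\mathcal O$ is scalar,
\[
[\Theta,\sJ\mathcal O]=-\sJ(\Theta\mathcal O+\mathcal O\Theta)=-\mathcal C+(\text{order }-n/2-1).
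\]
The unknown $e^\Theta U$ has generator $e^\Theta\mathcal Be^{-\Theta}+(\pa_te^\Theta)e^{-\Theta}$, which we expand in a finite Lie series. The operator $\mathcal T$ is scalar of order one, so $[\Theta,\mathcal T]$ has order $-(n+1)/2$. The same holds for $[\Theta,\mathcal S+\mathcal C]$, for $\pa_t\Theta$ and for all the higher commutators. All these terms are Hamiltonian.

Each further commutator with $\Theta$ gains half a derivative, and $e^{t\Theta}$, $|t|\le1$, is bounded on $H^m$ for $|m|\le k$. So, if the series is long enough, its remainder maps $H^{-k}$ to $L^2$. Up to this remainder we recover \eqref{gen}, with $\mathcal C$ of order $-(n+1)/2$.

After $2k$ steps, the generator is skew-symmetric up to an operator bounded from $H^{-k}$ to $L^2$. The $L^2$ energy identity gives the result. The construction is local in time and involves finitely many derivatives of $V$ and $a$. This determines $k'$ and shows that the constants are uniform.
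\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We assume that $\Pi_Ju(0)\in\cG$ and that $|g_j|\le|j|$ for all $|j|>J$. By Proposition \ref{prop:low}, this event has probability at least $1-\e^{1/200}$. On it,
\begin{equation}\label{init}
|u_j(0)|\lesssim\e^{0.99}|j|^{1-s}\qquad\text{for all }j .
\end{equation}
By Proposition \ref{prop:known}$(iii)$ there is a solution which is continuous with values in $H^{\sigma+2}$. We consider $t\ge0$; the argument for $t\le0$ is the same. We decompose
\[
u=u^0+w,\qquad u^0=\Pi_{J_0}u .
\]
Fix a smooth even function $\mathsf s$ with values in $[0,1]$, equal to $0$ for $|\xi|\le\frac12$ and to $1$ for $|\xi|\ge1$. Put $S_\lambda=\mathsf s(D/\lambda)$ and
\[
Y(t)=\sup_{\lambda\ge1}\lambda^\sigma\|\Gamma_{u(t)}S_\lambda u(t)\|_E .
\]
The function $Y$ is continuous. By \eqref{Gam}, $\|u\|_{\sigma-1}\lesssim Y\lesssim\|u\|_{\sigma+1}$.

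We make the following bootstrap assumptions on an interval $[0,T_*]$ with $T_*\le T$:
\begin{equation}\label{boot}
\|u\|_r\le\e^{1/2},\qquad Y\le\e^{1/2},\qquad\|w\|_r\le\e^{9M/10},\qquad\tfrac12\le\pa_{x_0}\phi\le2 .
\end{equation}
They hold strictly at $t=0$. Indeed, \eqref{init} gives $\|u(0)\|_{\sigma+1}\lesssim\e^{0.99}$ and $\|w(0)\|_r\lesssim\e^{0.99}J_0^{r+2-s}\le\e^M$. We shall improve all four bounds.

We first record that $dX(u^0)$ is almost local in frequency:
\begin{equation}\label{local}
\|\Pi_{J'}\,dX(u^0)(1-\Pi_{J''})w\|_8\lesssim\e^{2M}\qquad\text{if }J''\ge J'+4MJ_0 .
\end{equation}
To see this, expand $dX(u^0)$ in its Taylor series at the origin. By translation invariance, the term of degree $m$ changes the modulus of a frequency by at most $mJ_0$. So the terms with $m<4M$ do not contribute, and the remainder is $O(\|u^0\|_{10}^{4M})$.

\subsection{The low modes and the stretching of the surface}

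\begin{lemma}\label{lem:L}
On $[0,T_*]$ we have $|\pa_{x_0}\phi-1|\lesssim\e^{4/5}$, and the first bound in \eqref{lowconcl} holds for all $j\in\cJ$. In particular
\begin{equation}\label{lowb}
\|u^0\|_{\sigma+1}\lesssim\e^{0.99},\qquad\|u^0\|_{s-1}\lesssim1,\qquad\|\Pi_{J_1}w\|_r\lesssim\e^{M-1}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x_0$ and consider the curve $z=(\Pi_Ju,x,p)$ with $x=\phi(t,x_0)$ and $p=\e^{3M}/\pa_{x_0}\phi(t,x_0)$. Then $\dot x=V(u)(x)$, $\dot p=-p\,\pa_xV(u)(x)$ and $|p|\le2\e^{3M}$. We check \eqref{forced}.

Since $\|u-\Pi_Ju\|_r\le\e^{9M/10}$, the $x$ and $p$ components of $\dot z-X_K(z)$ are $\prec\e^{9M/10}$ in the norm $|\cdot|_\beta$. The $u_j$ component is
\[
\big(X(u)-X(\Pi_Ju)\big)_j+\ii\,\pa_{\bar u_j}Q+\ii p\,\pa_{\bar u_j}V .
\]
The last term is $\prec\e^{3M}$.

For every $j\in\cJ$, the first term is $\lesssim\e^{9M/10}$. By Proposition \ref{prop:four} and translation invariance, each monomial of $\pa_{\bar u_j}Q$ contains a mode of modulus at least $J/6$. So the second term is $\prec\e^{9M/10}$. This suffices for $|j|\ge J/10$, where $\beta_j\gtrsim\e^{4M/5}$.

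Let $|j|<J/10$. Then each monomial of $\pa_{\bar u_j}Q$ contains two modes of modulus at least $J/5$, so this term is $\prec\e^{9M/5}$. Moreover, in $H^8$,
\[
X(u)-X(\Pi_Ju)=dX(u^0)(1-\Pi_J)w+O(\|w\|_{10}^2).
\]
By \eqref{local} its $j$-th coefficient is $\lesssim\e^{9M/5}$. This suffices, because $\beta_j\ge\e^M$.

Thus \eqref{forced} holds, and Proposition \ref{prop:low} gives the first two assertions. In particular $|u_j|\lesssim\e^{0.99}|j|^{-s}+\e^M$ for $|j|\le J_1$. Since $J_0^{-s}=\e^M$, the bounds \eqref{lowb} follow.
\end{proof}

\subsection{The intermediate modes}

\begin{lemma}\label{lem:I}
On $[0,T_*]$ we have $\|w\|_r\lesssim\e^{19M/20}$.
\end{lemma}

\begin{proof}
Fix an integer $k\ge M/\kappa$. Let $k'$ be the index which Proposition \ref{prop:adiabatic} associates with $k+1$.

\smallskip\noindent\emph{Step 1: a background which is smooth in time.} For each integer $n\in[0,T_*]$, let $v_n$ solve the Galerkin system $\dot v_n=\Pi_{J_0}X(v_n)$ with $v_n(n)=u^0(n)$. Its linear part generates isometries. Its nonlinear part has Lipschitz constant $\lesssim J_0^2\e^{1/2}\le1$ on balls of radius $O(\e^{1/2})$ in $H^{10}$. Hence, for $|t-n|\le2$, we have $\|v_n\|_{10}\lesssim\e^{1/2}$ and
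\[
\|\pa_t^mv_n\|_{k'}\lesssim J_0^{3k'}\e^{1/2}\le\e^{1/3},\qquad m\le k' .
\]
The function $u^0$ solves the same system up to an error $O(J_0^2\e^{9M/10})$ in $H^{10}$. So $\|v_n-u^0\|_{10}\lesssim J_0^2\e^{9M/10}$ for $t\in[0,T_*]$, $|t-n|\le2$.

We glue the $v_n$ by a partition of unity in time with uniformly bounded derivatives. This gives a curve $v$ which satisfies the hypothesis of Proposition \ref{prop:adiabatic}, with $\|v-u^0\|_{10}\lesssim J_0^2\e^{9M/10}$.

\smallskip\noindent\emph{Step 2: the equation for $w$.} From $\dot w=(1-\Pi_{J_0})X(u)$ we get $\dot w=dX(v)w+f$, where
\[
f=(1-\Pi_{J_0})X(u^0)-\Pi_{J_0}dX(u^0)w+\big(dX(u^0)-dX(v)\big)w+O(\|w\|_{10}^2).
\]
We estimate the terms in $H^1$. By \eqref{lowb} and the tame estimate, $\|X(u^0)\|_{s-3}\lesssim1$. So the first term is $\lesssim J_0^{4-s}\le\e^{M-1}$. By \eqref{local} and \eqref{lowb}, the second is $\lesssim\|\Pi_{J_1}w\|_{10}+\e^{2M}\lesssim\e^{M-1}$. The last two are $\lesssim J_0^2\e^{9M/5}$. Thus $\|f\|_1\lesssim\e^{M-1}$. Moreover
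\[
\|w\|_{-k}\le\|\Pi_{J_1}w\|_0+J_1^{-k}\|w\|_0\lesssim\e^{M-1}.
\]

\smallskip\noindent\emph{Step 3: conclusion.} Proposition \ref{prop:adiabatic}, together with \eqref{Gam} and \eqref{lin}, gives $\|w\|_{-1/2}\lesssim T\e^{M-1}=\e^{M-N-1}$. We interpolate with $\|w\|_{\sigma-1}\lesssim1$. Since $\sigma\ge100r$ and $M\ge50(N+1)$, we obtain $\|w\|_r\lesssim\e^{(0.98)^2M}\le\e^{19M/20}$.
\end{proof}

\subsection{The very high modes}

\begin{lemma}\label{lem:H}
On $[0,T_*]$ we have $Y\lesssim\e^{0.99}$.
\end{lemma}

\begin{proof}
In this proof $\Gamma=\Gamma_{u(t)}$, and $C_0$ denotes an absolute exponent which may increase from line to line. We use \eqref{lin} and Proposition \ref{prop:adiabatic} with $v=u$ and $k=1$. This is allowed: differentiating the equation gives $\|\pa_t^mu\|_{k'}\lesssim\|u\|_{3k'}\lesssim\e^{1/2}$ for $m\le k'$, as $\sigma$ exceeds an absolute constant.

Let $\lambda\ge\e^{-1}$, and set
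\[
\lambda'=\lambda^{1-\frac1{20\sigma}},\qquad\tilde w=S_{\lambda'}u,\qquad W=\Gamma\tilde w .
\]
By \eqref{boot},
\begin{equation}\label{Wb}
\|W\|_E\le\lambda^{-\sigma+\frac1{20}},\qquad\|\tilde w\|_{10}\lesssim\lambda^{12-\sigma}.
\end{equation}

\smallskip\noindent\emph{Step 1: the source term.} Let $f=\pa_t\tilde w-dX(u)\tilde w$. We claim that
\begin{equation}\label{src}
\|S_{\lambda/4}\Gamma f\|_E\lesssim\lambda^{-\sigma-1}.
\end{equation}
Since $\pa_t\tilde w=S_{\lambda'}X(u)$, we have $\|f\|_8\lesssim\lambda^{12-\sigma}$ and, in $H^8$,
\[
f=X(u-\tilde w)-(1-S_{\lambda'})X(u)+O(\|\tilde w\|_{10}^2).
\]
The multiplier $S_{\lambda/32}$ annihilates the second term. The function $u-\tilde w$ has frequencies at most $\lambda'$. So the tame estimate with $m=20\sigma(\sigma+4)$ gives
\[
\|S_{\lambda/32}X(u-\tilde w)\|_1\lesssim\lambda^{3-m}(\lambda')^m=\lambda^{-\sigma-1}.
\]
By \eqref{Wb}, the quadratic term obeys the same bound. Hence $\|\Gamma S_{\lambda/32}f\|_E\lesssim\lambda^{-\sigma-1}$.

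The function $(1-S_{\lambda/32})f$ has frequencies at most $\lambda/32$. It contributes to \eqref{src} only through its product with the frequencies of $B$ above $\lambda/16$. Since $B$ is bounded in $H^{\sigma-3}$, this contribution is $\lesssim\lambda^{4-\sigma}\lambda^{12-\sigma}$. The claim follows.

\smallskip\noindent\emph{Step 2: a cut-off carried by the flow.} Define $q$ by $q(t,\phi(t,x_0))=\pa_{x_0}\phi(t,x_0)$. Then $\frac12\le q\le2$ and $q_t+Vq_x=V_xq$. Differentiating the identity $\log\pa_{x_0}\phi=\int_0^tV_x(t',\phi)\,dt'$ gives, by induction, $|\pa_x^nq|\lesssim T^n$ for $n\le\sigma-10$. Set
\[
b(t,x,\xi)=\mathsf s\big(q(t,x)\xi/\lambda\big),\qquad\mathcal P=\mathrm{Op}(b).
\]
The symbol $b$ vanishes for $|\xi|\le\lambda/4$, equals $1$ for $|\xi|\ge2\lambda$, and solves
\begin{equation}\label{transp}
b_t+Vb_x-V_x\,\xi\,\pa_\xi b=0 .
\end{equation}
We need only an absolute number of seminorms. Those of $b$ in $S^0$, and those of $\lambda^{1/2}b$ in $S^{1/2}$, are $\lesssim T^{C_0}$.

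By \eqref{transp} and symbolic calculus, the operator $\lambda^{1/2}(\pa_t\mathcal P+[V\pa_x,\mathcal P])$ has order $-1/2$. So do $\lambda^{1/2}[\mathcal P,V_x]$ and $\lambda^{1/2}[\mathcal P,a]$, while $\lambda^{1/2}[\mathcal P,\Lambda]$ has order $1/2$. As $E=H^{-1/4}\times H^{1/4}$ and $\mathcal R$ is smoothing, we conclude that
\begin{equation}\label{comm}
\big\|\pa_t\mathcal P+[\mathcal P,\mathcal A+\mathcal R]\big\|_{E\to E}+\|\mathcal P\|_{E\to E^{-1}}\lesssim T^{C_0}\lambda^{-1/2}.
\end{equation}

The function $y=\mathcal PW$ solves
\[
\dot y=(\mathcal A+\mathcal R)y+\big(\pa_t\mathcal P+[\mathcal P,\mathcal A+\mathcal R]\big)W+\mathcal PS_{\lambda/4}\Gamma f .
\]
By \eqref{init}, $\|y(0)\|_E\lesssim(\lambda')^{3-s}\le\lambda^{-\sigma-1}$. Proposition \ref{prop:adiabatic}, with \eqref{Wb}, \eqref{src} and \eqref{comm}, gives
\[
\|y(t)\|_E\lesssim T^{C_0}\lambda^{-\sigma-2/5}.
\]

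\smallskip\noindent\emph{Step 3: conclusion.} We have
\[
\Gamma S_{4\lambda}u=\Gamma S_{4\lambda}\tilde w=S_{4\lambda}y+S_{4\lambda}(1-\mathcal P)W+[\Gamma,S_{4\lambda}]\tilde w .
\]
The symbols of $S_{4\lambda}$ and $1-\mathcal P$ have disjoint supports, and $\lambda^{1/2}\mathsf s(\xi/4\lambda)$ is bounded in $S^{1/2}$. Hence $\lambda^{1/2}S_{4\lambda}(1-\mathcal P)$ and $\lambda^{1/2}[B,S_{4\lambda}]$ have order $-1/2$. The last two terms above are therefore $\lesssim T^{C_0}\lambda^{-1/2}\|W\|_E$ in $E$. It follows that
\[
\lambda^\sigma\|\Gamma S_{4\lambda}u\|_E\lesssim T^{C_0}\lambda^{-2/5}\le\e\qquad\text{for }\lambda\ge\lambda_0:=\e^{-3(C_0N+1)} .
\]
For $1\le\lambda\le4\lambda_0$ we use \eqref{Gam}, \eqref{lowb} and \eqref{boot}:
\[
\lambda^\sigma\|\Gamma S_\lambda u\|_E\lesssim\|u^0\|_{\sigma+1}+\lambda_0^\sigma\|w\|_1\lesssim\e^{0.99}.
\]
Here we used that $9M/10\ge3\sigma(C_0N+1)+1$. This is compatible with Section \ref{sec:const}, because $C_0$ is absolute.
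\end{proof}

\subsection{Conclusion of the proof}

Lemmas \ref{lem:L}, \ref{lem:I} and \ref{lem:H}, together with $\|u\|_r\lesssim Y$, improve all the bounds in \eqref{boot}. By continuity and Proposition \ref{prop:known}$(iii)$, the solution exists on $[0,T]$, and the three lemmas hold on this interval. Lemma \ref{lem:L} gives the second bound in \eqref{mainest}.

For $j\in\cJ$ let $\Omega_j$ be as in Proposition \ref{prop:low}, and put $\Omega_j=\sqrt{|j|}$ for $|j|>J$. By \eqref{init}, the modes $|k|>J$ contribute $O(\e^M)$ to $\pa_{I_j}Z(I(0))$ for $|j|\le J_1$. This gives the expansion of $\Omega_j$ in the theorem. Finally, the left side of the first bound in \eqref{mainest} is at most
\[
\e^{4/5}\Big(\sum_{0<|j|\le J_0}|j|^{2r}\beta_j^2\Big)^{1/2}+\|w(t)\|_r+\|w(0)\|_r\lesssim\e^{1.79}.
\]
This is less than $\e^{3/2}$ for small $\e$. The same estimate holds if the sum in \eqref{mainest} is restricted to $|j|\le\e^{-\kappa}$. Theorem \ref{thm:main} is proved. \qed

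\end{document}
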